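\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\RD}{\mathrm{RapDec}}
\def\inn#1#2{\langle#1,#2\rangle}

\begin{document}

\title[Oscillatory integral operators and cubic forms]{Sharp $L^p$ estimates for oscillatory integral operators under a cubic non-degeneracy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In odd dimensions, Stein's range $p \geq 2\cdot\frac{n+1}{n-1}$ for H\"ormander-type operators cannot be improved in general. It is shown to improve to $p \geq 2\cdot\frac{n+2}{n}$ whenever the underlying hypersurfaces have no third order contact with a plane of dimension $\frac{n-1}{2}$. This condition is generic, and the new range is sharp under it. In high dimensions a generic cubic form gives a gain at leading order: in every signature, the exponent $2+\frac{4}{n}$ may be lowered to $2+\frac{3.71}{n}$. Neither result requires the phase to be analytic or translation invariant.
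\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $n \geq 3$, $d := n-1$ and $e(t) := e^{2\pi i t}$. Consider a smooth real phase $\phi(x;\omega)$, defined on an open subset of $\R^n \times \R^d$, with the following properties:
\begin{itemize}
\item[H1)] The matrix $\partial^2_{x\omega}\phi$ has rank $d$. Thus $\omega \mapsto \partial_x\phi(x;\omega)$ locally parametrises a hypersurface $\Sigma_x \subset \R^n$.
\item[H2)] Each $\Sigma_x$ has non-vanishing Gaussian curvature.
\end{itemize}
Given a smooth amplitude $a$, compactly supported in the domain of $\phi$, the associated \emph{H\"ormander-type operator} is
\begin{equation*}
T^{\lambda}f(x) := \int_{\R^d} e\big(\lambda\phi(x/\lambda;\omega)\big)\,a(x/\lambda;\omega)f(\omega)\,\ud\omega, \qquad \lambda \geq 1.
\end{equation*}
The problem, which goes back to \cite{Hormander}, is to find the exponents $p$ for which
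\begin{equation}\label{main est}
\|T^{\lambda}f\|_{L^p(\R^n)} \lesssim_{\varepsilon,\phi,a} \lambda^{\varepsilon}\|f\|_{L^p(\R^d)} \qquad \text{for all $\varepsilon > 0$.}
\end{equation}

Stein \cite{Stein} proved \eqref{main est} for $p \geq 2\cdot\frac{n+1}{n-1}$, and Bourgain \cite{Bourgain} showed that this is best possible when $n$ is odd. When $n$ is even the sharp range is $p \geq 2\cdot\frac{n+2}{n}$, by work of Bourgain--Guth \cite{BG}. Hickman--Iliopoulou \cite{HI}, extending the definite case of \cite{GHI}, found the sharp range for each value $\sigma$ of the signature of the second fundamental form of $\Sigma_x$. For odd $n$ it is
\begin{equation}\label{HI range}
p \geq 2\cdot\frac{\sigma+2(n+1)}{\sigma+2(n-1)}.
\end{equation}

These theorems describe the worst phase with given second order geometry. The worst phases are very special, and since \cite{Bourgain} it has been a problem to determine how much better a typical phase behaves. This article gives an explicit answer in terms of the \emph{third} order geometry of the $\Sigma_x$. For odd $n$ the relevant condition is as follows.
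\begin{itemize}
\item[H3)] If $(x;\omega) \in \supp a$ and $\xi := \partial_x\phi(x;\omega)$, then there is no linear subspace $W \subset \R^n$ of dimension $\frac{n-1}{2}$ such that $\mathrm{dist}(\xi+w,\Sigma_x) = O(|w|^4)$ as $w \to 0$ in $W$.
\end{itemize}

\begin{theorem}\label{main thm}
Let $n \geq 3$ be odd and suppose that H1), H2) and H3) hold. Then \eqref{main est} holds for all
\begin{equation}\label{main range}
p \geq 2\cdot\frac{n+2}{n}.
\end{equation}
\end{theorem}

The content of the theorem lies in the case $\sigma = 0$, where \eqref{HI range} is Stein's range. For instance, when $n = 3$ the exponent $4$ is replaced by $10/3$, which is the sharp exponent for \emph{definite} phases. It suffices that neither asymptotic line of $\Sigma_x$ has third order contact with the surface.

To express H3) in coordinates, write $x = (x',x_n)$. After localising and rotating, $\det\partial^2_{x'\omega}\phi \neq 0$, so that $\Sigma_x$ is the graph of a function $h_x$. At the point $u = \partial_{x'}\phi(x;\omega)$ put
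\begin{equation}\label{jets}
Q := \nabla^2h_x(u), \qquad C := \nabla^3h_x(u).
\end{equation}
Then H3) says that the quadratic form $Q$ and the cubic form $C$ do not both vanish on a subspace of dimension $m := \frac{n-1}{2}$. The $m$-dimensional isotropic subspaces of $Q$ depend on at most $\binom{m}{2}$ parameters, whilst vanishing on one of them imposes $\binom{m+2}{3}$ conditions on $C$. Hence H3) holds on an open dense set of pairs $(Q,C)$. In particular, it holds near a given point for a generic phase.

For analytic phases, some improvement is possible under a weaker hypothesis.

\begin{theorem}\label{analytic thm}
Let $n \geq 3$ be odd and let $\phi$ be real analytic and satisfy H1) and H2). If no $\Sigma_x$ contains a relatively open piece of an affine $\frac{n-1}{2}$-plane, then \eqref{main est} holds for some $p < 2\cdot\frac{n+1}{n-1}$.
\end{theorem}

Both Stein's exponent and \eqref{main range} have the form $2+\frac4n+O(n^{-2})$. For a generic cubic form the coefficient $4$ can itself be lowered, in either parity.

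\begin{theorem}\label{generic thm}
Let $c > 3+\frac{1}{\sqrt2} = 3.707\ldots$ and let $n$ be sufficiently large, depending on $c$. There is an open dense set $\mathcal{G}_n$ of cubic forms on $\R^{n-1}$ with the following property. If H1) and H2) hold, and if $\det\partial^2_{x'\omega}\phi \neq 0$ and $C \in \mathcal{G}_n$ on $\supp a$, then \eqref{main est} holds for all $p \geq 2+\frac{c}{n}$.
\end{theorem}

\subsection{Sharpness}
Bourgain's example shows that H3) cannot be omitted from Theorem~\ref{main thm}. The range of exponents cannot be enlarged either.

\begin{proposition}\label{sharp prop}
For every odd $n \geq 3$ there is a H\"ormander-type operator of signature $0$ which satisfies H3) and for which \eqref{main est} fails whenever $2 \leq p < 2\cdot\frac{n+2}{n}$.
\end{proposition}

\subsection{Non-sharpness}
The constant in Theorem~\ref{generic thm} is not claimed to be optimal, and individual phases can do better than \eqref{main range}. For extension operators the conjectured range is $p > 2\cdot\frac{n}{n-1}$ in every signature. For the elliptic paraboloid this follows from the local smoothing theorem announced in \cite{OAI}. The present methods do not use that result, and they do not settle the conjecture for hyperbolic paraboloids, whose cubic form is zero.

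\subsection{Relation to earlier work}
In signature $0$, estimates beyond Stein's range were first proved by Bourgain \cite{Bourgain} for $n = 3$. They were extended to all odd dimensions by Chen--Gan--Guo--Hickman--Iliopoulou--Wright \cite{CGGHIW}. Recently, Ballesta-Yag\"ue--Hickman--Roy \cite{BHR} went beyond \eqref{HI range} in every signature. These results treat translation-invariant phases under a non-compression hypothesis on the associated curves. The gain in \cite{BHR} rests on the maximal estimates of \cite{CGGHIW}, depends on the phase, and is not explicit. Non-compression hypotheses are also studied in \cite{DGGZ, GLX}.

Condition H3) is of a different nature. It concerns one hypersurface $\Sigma_x$ at a time, and it does not prevent Kakeya compression: the curves in Proposition~\ref{sharp prop} compress into a variety of the smallest possible dimension, $\frac{n+1}{2}$. For extension operators in $\R^3$, the influence of third order terms on the transversality of negatively curved surfaces was studied by Buschenhenke--M\"uller--Vargas \cite{BMV} and Guo--Oh \cite{GO}. Bilinear estimates at the exponent \eqref{main range}, under an additional separation hypothesis, are due to Lee \cite{Lee}.

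\subsection{The r\^ole of the cubic form}
Suppose that the wave packets through a point $x$ are all tangent to a subspace. Their frequencies then lie near a set of the form
\begin{equation*}
\Xi = \{u : \mathrm{proj}_U\nabla h_x(u) = \text{const}\},
\end{equation*}
where $U \subset \R^d$ is a space of normal directions. Transverse equidistribution, in the sense of Guth \cite{Guth18}, holds in those directions of $U$ in which $\nabla^2h_x|_U$ is non-degenerate. For a hyperbolic paraboloid this form is constant along $\Xi$ and may be zero, which is one source of the dependence on $\sigma$ in \eqref{HI range}.

If the cubic form is non-trivial, then $\nabla^2h_x|_U$ \emph{varies} along $\Xi$. Under H3), when $\dim U = m$, it can only vanish on a lower dimensional part of $\Xi$, and such a set is invisible to a broad norm. Equidistribution is thereby restored in one direction.

The difficulty is that parabolic rescaling of a cap of radius $\rho$ multiplies the cubic form by $\rho$. Thus H3) degenerates during the induction on scales, and the broad estimate loses a power of $\rho$. This must be paid for by the gain from the preceding narrow steps. In Theorem~\ref{main thm} the loss and the gain are exactly equal, so no power of $\rho$ can be wasted.

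\subsection{Methodology: broad estimates}
Theorems~\ref{main thm} and~\ref{generic thm} are deduced from a single statement. Cubic forms are identified with symmetric trilinear forms, and $C(u) := C(u,\cdot,\cdot)$. The $Q$-orthogonal complement of a subspace $U$ is denoted by $U^Q$.

\begin{definition}\label{adm def}
Let $2 \leq k \leq l \leq n-1$ and $r \geq 1$ be integers. Let $\mathcal{O}$ be an open, $\mathrm{GL}_d(\R)$-invariant set of pairs $(Q,C)$ with $Q$ non-degenerate. It is \emph{$(k,l,r)$-admissible} if, for each compact $\mathcal{K} \subset \mathcal{O}$ and each $K \geq 1$, there is some $\gamma > 0$ for which the following holds.

Let $(Q,C) \in \mathcal{K}$, $0 < \rho \leq \gamma$, $u_0 \in \R^d$ and let $U \subset \R^d$ be a subspace of dimension $n-l$. Consider the points $u \in B(0,4)$, within distance $\gamma$ of $u_0+U^Q$, at which
\begin{equation*}
\big(\rho^{-1}Q+C(u)\big)\big|_U
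\end{equation*}
has fewer than $r$ eigenvalues of modulus at least $\gamma$. All these \emph{exceptional points} lie within $K^{-1}$ of a single affine subspace of dimension $k-2$.
\end{definition}

\begin{theorem}\label{general thm}
Suppose that on $\supp a$ the pairs \eqref{jets} belong to a $(k,l,r)$-admissible set. Let $s_1 := k-1+\frac r2$ and suppose that
\begin{equation}\label{numerology}
\frac d2 < s \leq s_1, \qquad s < l, \qquad r\cdot\frac{2s-d}{2s_1-d} \leq 2(d+2-k-s).
\end{equation}
Then \eqref{main est} holds for all $p \geq 2+\frac2s$.
\end{theorem}

The proof uses the broad/narrow method of \cite{BG} and polynomial partitioning as in \cite{Guth16, Guth18, GHI}. The induction on dimension in \cite{Guth18, GHI, HI} applies equidistribution at many scales, which here would lose a power of $\rho$ each time. Instead, the mass is partitioned simultaneously in all coordinate projections to $\R^{l+1}$. Only hypersurfaces then appear, and equidistribution is used once. It is combined with a multilinear restriction estimate on slices, whose frequency supports are controlled by a minimax construction.

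\subsection{Structure of the article}
\begin{itemize}
\item Proposition~\ref{sharp prop} is proved in \S\ref{nec sec}.
\item Notation and the tools taken from the literature are set out in \S\ref{prelim sec}.
\item In \S\ref{cubic sec}, Theorems~\ref{main thm} and~\ref{generic thm} are reduced to Theorem~\ref{general thm}.
\item The equidistribution estimates are proved in \S\ref{eq sec}, and the broad estimate in \S\ref{broad sec}.
\item Theorems~\ref{general thm} and~\ref{analytic thm} are proved in \S\ref{linear sec}.
\end{itemize}

\section{Necessary conditions}\label{nec sec}

\subsection{Overview}
As in \cite{HI}, the example for Proposition~\ref{sharp prop} is a tensor product. Let $n = 2m+1$ and, for $t \in \R$ and $\xi \in \R^2$, define
\begin{equation*}
\psi_0(t;\xi) := t\xi_1\xi_2+\tfrac12t^2\xi_2^2, \qquad \psi_1(t;\xi) := \psi_0(t;\xi)+t(\xi_1+t\xi_2)^3+t\xi_2^3.
\end{equation*}
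The phase is
\begin{equation*}
\phi(x;\omega) := \inn{x'}{\omega}+\psi_1(x_n;\omega_1,\omega_2)+\sum_{j=2}^m\psi_0(x_n;\omega_{2j-1},\omega_{2j}).
\end{equation*}
Here $h_0(u) = \sum_{j=1}^mu_{2j-1}u_{2j}+u_1^3+u_2^3$, so H1) and H2) hold near the origin, with signature $0$.

To check H3) at the origin, let $W$ be an $m$-dimensional isotropic subspace and let $W_1$ be its projection to the $(u_1,u_2)$-plane. Since $W = W^Q$, the $Q$-orthogonal complement of $W_1$ in that plane lies in $W$, and so is isotropic. Therefore $W_1$ is either the whole plane or a coordinate axis, and $u_1^3+u_2^3$ does not vanish identically on it. As H3) is an open condition, it holds for an amplitude $a$ of small support which equals $1$ near the origin.

For $i = 0,1$ and $y \in \R^2$ write
\begin{equation*}
S_{i,t}\,g(y) := \int_{\R^2}e\big(\inn{y}{\xi}+\lambda\psi_i(t;\xi)\big)g(\xi)\,\ud\xi.
\end{equation*}
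Below, $c > 0$ is a small constant and $|t| \leq c$.

\subsection{Hyperbolic example}
This factor is Bourgain's \cite{Bourgain}. Let $g_0(\xi) := e(\lambda\xi_1^2/2)\chi(\xi)$, where $\chi \geq 0$ is a bump function of small support with $\chi(0) = 1$. In terms of $\zeta := \xi_1+t\xi_2$, the total phase is
\begin{equation*}
\lambda\zeta^2/2+y_1\zeta+(y_2-ty_1)\xi_2.
\end{equation*}
Stationary phase in $\zeta$ gives $|S_{0,t}\,g_0(y)| \gtrsim \lambda^{-1/2}$ when $|y_1|/\lambda$ and $|y_2-ty_1|$ are sufficiently small. Hence
\begin{equation}\label{ex 1}
\int_{|y| \leq c\lambda}|S_{0,t}\,g_0|^p \gtrsim \lambda^{1-p/2}.
\end{equation}

\subsection{Cubic example}
One has $(\partial_{\xi_2}-t\partial_{\xi_1})\psi_1 = t(\xi_1+3\xi_2^2)$. Consequently, if $v(\xi) := (-\xi_1-3\xi_2^2,0)$, then the point $v(\xi)-\partial_\xi\psi_1(t;\xi)$ lies on the line $y_2 = ty_1$ for every $\xi$.

Choose $\sim\lambda$ disjoint discs $\theta$ of radius $c\lambda^{-1/2}$, with centres $\xi_\theta$ sufficiently close to the origin. Let $g_\theta(\xi) := e(-\lambda\inn{v(\xi_\theta)}{\xi})\mathbf{1}_\theta(\xi)$. Then $|S_{1,t}\,g_\theta| \gtrsim \lambda^{-1}$ on a disc of radius $\sim\lambda^{1/2}$ centred on the above line. Thus $\sum_\theta|S_{1,t}\,g_\theta|^2$ has integral $\gtrsim 1$ over a set of area $O(\lambda^{3/2})$. If $g_1 := \sum_\theta\pm g_\theta$ with random signs, then the Khintchine and H\"older inequalities give
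\begin{equation}\label{ex 2}
\mathbb{E}\int_{|y| \leq c\lambda}|S_{1,t}\,g_1|^p \gtrsim \lambda^{\frac32(1-p/2)}.
\end{equation}

\subsection{Tensored example}
Let $f := g_1\otimes g_0\otimes\dots\otimes g_0$, so that $\|f\|_p \lesssim 1$. Multiplying \eqref{ex 1} and \eqref{ex 2} and integrating in $x_n = \lambda t$,
\begin{equation*}
\mathbb{E}\|T^\lambda f\|_p^p \gtrsim \lambda^{1+(m+\frac12)(1-p/2)}.
\end{equation*}
Since $m+\frac12 = \frac n2$, the estimate \eqref{main est} forces $p \geq 2+\frac4n$. This proves Proposition~\ref{sharp prop}.

\section{Proof of the main theorems: Preliminaries}\label{prelim sec}

\subsection{Reductions}\label{red sec}
By a partition of unity, $a$ may be assumed to have small support. Replace $\phi$ by $c^{-1}(\phi(x_0+cx;\omega)-\phi(x_0;\omega))$ and $\lambda$ by $c\lambda$, for a small $c$. This does not alter the hypersurfaces. One may then suppose that the $x$-support of $a$ lies in $[-1,1]^n$, that all hypotheses hold for $x$ in a much larger ball, and that $x' \mapsto \partial_\omega\phi(x;\omega)$ is uniformly bi-Lipschitz there. Expanding $a$ as a Fourier series in $\omega$ removes the amplitude. From now on, therefore,
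\begin{equation*}
T^\lambda f(x) = \int e\big(\lambda\phi(x/\lambda;\omega)\big)f(\omega)\,\ud\omega,
\end{equation*}
where $f$ is supported in a small ball, and the norm is taken over $X_\lambda := [-\lambda,\lambda]^n$. Implicit constants may depend on $\phi$. The symbol $\RD(R)$ denotes a quantity which is $O_M(R^{-M})$ for every $M$.

\subsection{Parabolic rescaling}\label{rescale sec}
Fix $\omega_0$, and define $X(v,x_n)$ by the equation $\partial_\omega\phi(X,x_n;\omega_0) = v$. Given a small $\rho > 0$, and a $v$ for which the curve $x_n \mapsto (X(v,x_n),x_n)$ meets $[-3,3]^n$, set
\begin{equation}\label{rescaled phase}
\tilde\phi(x;\omega) := \rho^{-2}\big[\phi(X,x_n;\omega_0+\rho\omega)-\phi(X,x_n;\omega_0)-\rho\inn{v}{\omega}\big],
\end{equation}
where $X = X(v+\rho x',x_n)$. Any such $\tilde\phi$ is called a \emph{$\rho$-phase}. By Taylor's theorem,
\begin{equation*}
\tilde\phi(x;\omega) = \inn{x'}{\omega}+\int_0^1(1-t)\inn{\partial^2_{\omega\omega}\phi(X,x_n;\omega_0+t\rho\omega)\,\omega}{\omega}\,\ud t.
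\end{equation*}
Hence the $\rho$-phases are uniformly smooth for $x \in [-4,4]^n$ and $|\omega| \leq 10$, and $\partial_{x'}\tilde\phi = \omega+O(\rho)$ in $C^1$.

Let $u_* := \partial_{x'}\phi(X,x_n;\omega_0)$ and $L := (\partial_vX)^{-\top}$, and let $h_*$ be the graphing function of $\phi$ at $(X,x_n)$. Differentiate \eqref{rescaled phase}, using $\partial_{x_n}X = -\nabla h_*(u_*)$. The graphing function of $\tilde\phi$ at $x$ is found to be
\begin{equation}\label{rescaled h}
h(u) = \rho^{-2}\big[h_*(u_*+\rho Lu)-h_*(u_*)-\rho\inn{\nabla h_*(u_*)}{Lu}\big].
\end{equation}
In particular, under the hypothesis of Theorem~\ref{general thm},
\begin{equation}\label{h expansion}
\nabla h(u) = Qu+O(\rho), \quad \nabla^2h(u) = Q+\rho C(u)+O(\rho^2), \quad \nabla^3h = O(\rho),
\end{equation}
where $(Q,C)$ lies in a fixed compact subset $\mathcal{K}$ of the admissible set. Write $G(x;\omega) := (-\nabla h(u),1)$ with $u = \partial_{x'}\tilde\phi(x;\omega)$. This vector is tangent to the curve through $x$ on which $\partial_\omega\tilde\phi(\,\cdot\,;\omega)$ is constant.

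\subsection{Broad functions}
In the rest of this section, and in \S\S\ref{eq sec}--\ref{broad sec}, $T^\lambda$ is the operator defined by a $\rho$-phase. Let $K$ be a large constant and let $\lambda$ be large in terms of $K$. Take smooth $\chi_\tau \geq 0$, supported in boundedly overlapping balls $\tau \subset B(0,2)$ of radius $K^{-1}$, whose sum is $1$ on the unit ball. For $f \in L^2(\R^d)$ put $T_\tau f := T^\lambda(\chi_\tau f)$.

Tile $\R^n$ by cubes $B$ of side $K$. For $x \in B$ define
\begin{equation*}
\Br_Nf(x) := \text{the $(N+1)$-st largest of the numbers $\|T_\tau f\|_{L^\infty(B)}$,}
\end{equation*}
interpreted as $0$ if there are at most $N$ caps $\tau$. Then
\begin{equation}\label{triangle}
\Br_{N+N'}(f+g) \leq \Br_Nf+\Br_{N'}g.
\end{equation}

H\"ormander's theorem \cite{Hormander} gives $\|T_\tau f(\,\cdot\,,x_n)\|_2 \lesssim \|f\|_2$, and Stein's theorem \cite{Stein} gives $\|T_\tau f\|_{2+4/d} \lesssim \|f\|_2$. The norms are taken within $3X_\lambda$, and the bounds are uniform over $\rho$-phases. The same bounds hold for $x$-derivatives, since these only change the amplitude. By Sobolev embedding on each $B$,
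\begin{equation}\label{classical}
\int_{B_R\cap2X_\lambda}(\Br_0f)^2 \lesssim_K R\|f\|_2^2, \qquad \int_{2X_\lambda}(\Br_0f)^{2+4/d} \lesssim_K \|f\|_2^{2+4/d}
\end{equation}
for every ball $B_R$ of radius $R \geq 1$.

\subsection{Wave packet decomposition}\label{wp sec}
Fix a small $\delta > 0$ and a ball $B_R$ centred in $X_\lambda$, where $1 \ll R \leq \lambda^{1-\delta}$. Write
\begin{equation*}
w := R^{1/2+\delta}, \qquad \alpha := R^{-1/2+2\delta}.
\end{equation*}
The following decomposition is taken from \cite[\S5, \S7]{GHI}. Up to an error which contributes $\RD(R)\|f\|_2$ to each $T_\tau f$ on $2B_R$, one has $f = \sum_{T \in \T}f_T$, where $\#\T \leq R^{O(1)}$ and:
\begin{enumerate}[i)]
\item $f_T$ is supported in a ball of radius $O(R^{-1/2})$ about a point $\omega_T$;
\item $\|\sum_{T \in \T'}f_T\|_2^2 \lesssim \sum_{T \in \T'}\|f_T\|_2^2 \lesssim \|f\|_2^2$ for every $\T' \subseteq \T$;
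\item $|T_\tau f_T| \leq \RD(R)\|f\|_2$ on $2B_R\setminus T$, where the tube $T$ is the $w$-neighbourhood of a curve $\Gamma_T$.
\end{enumerate}
Since $R \leq \lambda^{1-\delta}$, Taylor approximation allows $\Gamma_T$ to be taken as a polynomial graph over the $x_n$-axis, of degree $O_\delta(1)$ and with curvature $O(\lambda^{-1})$ on $4B_R$. If $x$ is within $O(w)$ of a point of $\Gamma_T\cap4B_R$, then the tangent at that point makes an angle $O(w/R)$ with $G(x/\lambda;\omega_T)$.

\subsection{Geometric tools}
A polynomial is \emph{non-singular} if its gradient does not vanish on its zero set.

\begin{lemma}[Polynomial partitioning \cite{GK, Guth16}]\label{partition lem}
Let $F \in L^1(\R^j)$ be non-negative and let $D \geq 1$. There is a product $P$ of non-singular polynomials, of degree at most $D$, such that $\{P \neq 0\}$ is a disjoint union of $O(D^j)$ open cells $O$, each satisfying $\int_OF \lesssim D^{-j}\int F$.
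\end{lemma}

\begin{lemma}[Transverse crossings {\cite[\S7]{GHI}}]\label{crossing lem}
Let $Z \subset \R^n$ be the zero set of a non-singular polynomial of degree at most $D$, and fix $C_1 \geq 1$. Consider the points $z \in Z\cap2B_R$ for which there is $y \in \Gamma_T$ with $|y-z| \leq C_1w$ and $\angle(T_y\Gamma_T,T_zZ) > \alpha$. They can be covered by $O_{D,\delta,C_1}(1)$ balls of radius $w/\alpha = R^{1-\delta}$.
\end{lemma}

Vectors $e_1,\dots,e_k$ are \emph{$\nu$-transverse} if $|e_j| \leq \nu^{-1}$ and $|e_1\wedge\dots\wedge e_k| \geq \nu$.

\begin{lemma}[Multilinear Kakeya \cite{BCT, Guth15}]\label{Kakeya lem}
Given $\nu,\delta > 0$ there is $\eta > 0$ with the following property. Let $e_1,\dots,e_k \in \R^n$ be $\nu$-transverse. Let $\T_j$ be a family of $w$-neighbourhoods of curves whose tangents make an angle at most $\eta$ with $e_j$. If $c_T \geq 0$ and $q$ runs over the lattice $w$-cubes which meet $B_R$, then
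\begin{equation*}
\sum_q\prod_{j=1}^k\Big(\sum_{T \in \T_j:\,T\cap2q \neq \emptyset}c_T\Big)^{\frac1{k-1}} \lesssim_{\nu,\delta} R^\delta\prod_{j=1}^k\Big(\sum_{T \in \T_j}c_T\Big)^{\frac1{k-1}}.
\end{equation*}
\end{lemma}

For $k = n$ this is the version for Lipschitz curves in \cite{Guth15}. For $k < n$, project to the span of the $e_j$ and apply H\"older's inequality to the cubes over a fixed $w$-cube of that span. Each tube meets $O(1)$ of these cubes.

\section{Admissible cubic forms}\label{cubic sec}

\subsection{Proof of Theorem~\ref{main thm}}
Let $d = 2m$.

\begin{lemma}\label{H3 lem}
The set of pairs $(Q,C)$ with $Q$ non-degenerate, which do not both vanish on any $m$-dimensional subspace, is $(m+1,m+1,1)$-admissible.
\end{lemma}

\begin{proof}
The set is invariant, and it is open since the Grassmannian is compact. Let $\dim U = m$. If $Q|_U = 0$, then $U^Q = U$ and $C|_U \neq 0$. By compactness there is therefore a constant $c = c(\mathcal{K}) > 0$ such that, for every $U$, some unit vectors $y \in U$ and $z \in U^Q$ satisfy
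\begin{equation*}
|Q(y,y)| \geq c \qquad \text{or} \qquad |C(z,y,y)| \geq c.
\end{equation*}
At an exceptional point, the affine function $\ell(u) := \rho^{-1}Q(y,y)+C(u,y,y)$ satisfies $|\ell(u)| < \gamma$. In the first case this is impossible for small $\gamma$. In the second, $\ell$ has derivative at least $c$ in modulus along the direction $z \in U^Q$. The exceptional points then lie within $O(\gamma)$ of $(u_0+U^Q)\cap\{\ell = 0\}$, which has dimension $m-1$.
\end{proof}

Take $k = l = m+1$, $r = 1$ and $s = s_1 = m+\frac12 = \frac n2$. Both sides of the last inequality in \eqref{numerology} are equal to $1$. After localising and rotating, Theorem~\ref{general thm} gives Theorem~\ref{main thm}.

\subsection{Proof of Theorem~\ref{generic thm}}
Let $J := \lfloor d^{1/2}\rfloor$ and $\Delta := \lceil4d^{3/4}\rceil$. Call a cubic form $C$ \emph{special} if there are a subspace $V \subseteq \R^d$, a quadratic form $M$ on $V$ and linearly independent vectors $z_1,\dots,z_J \in \R^d$ such that
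\begin{equation}\label{special}
\dim\ker\big(M+C(z_i)|_V\big) \geq \Delta \qquad \text{for $1 \leq i \leq J$.}
\end{equation}
Let $\mathcal{G}_n$ be the complement of the closure of the set of special forms. It is open and invariant.

\begin{lemma}\label{generic lem}
The set $\mathcal{G}_n$ is dense. If $k > J$ and $r := n-l-\Delta \geq 1$, then the pairs $(Q,C)$ with $Q$ non-degenerate and $C \in \mathcal{G}_n$ form a $(k,l,r)$-admissible set.
\end{lemma}

\begin{proof}
Fix $(V,M,z_1,\dots,z_J)$ and use a basis which begins with the $z_i$. The entries $C_{iab}$ with $i \leq J < a \leq b$ are independent coordinates of $C$. Hence the image of the linear map $C \mapsto (C(z_i))_{i=1}^J$ has codimension at most $J^2d \leq d^2$, and the same is true after restricting the forms to $V$. Quadratic forms of corank at least $\Delta$ have codimension $\binom{\Delta+1}{2}$. The $C$ satisfying \eqref{special} therefore form a set of codimension at least $J\Delta^2/2-d^2 \geq 3d^2$.

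The data $(V,M,z_1,\dots,z_J)$ depend on at most $2d^2$ parameters. Thus the special forms make up a semi-algebraic set of positive codimension, which is nowhere dense.

Suppose that admissibility fails for some $\mathcal{K}$ and $K$, along a sequence $\gamma \to 0$. Since $J-1 \leq k-2$, for each term of the sequence one can choose exceptional points $y_0,\dots,y_J$, each at distance at least $K^{-1}$ from the affine span of its predecessors. Put $z_i := y_i-y_0$ and $M_0 := (\rho^{-1}Q+C(y_0))|_U$. Each form $M_0+C(z_i)|_U$ has at least $\Delta$ orthonormal eigenvectors whose eigenvalues have modulus less than $\gamma$.

Pass to a subsequence along which $C$, $U$, the $z_i$, these eigenvectors and an orthonormal eigenbasis of $M_0$ all converge, and the eigenvalues of $M_0$ converge in $[-\infty,\infty]$. Let $V$ be spanned by the limiting eigenvectors of $M_0$ whose eigenvalues stay bounded, and let $M$ be the limiting form on $V$. The map $M_0$ is bounded on the chosen eigenvectors of $M_0+C(z_i)|_U$. Their limits therefore belong to $V$, and they lie in the kernel of $M+C(z_i)|_V$. The limiting $z_i$ are linearly independent, so the limiting $C$ is special. This is a contradiction, since the limit lies in $\mathcal{G}_n$.
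\end{proof}

Let $\frac12 < \beta < \frac{12-2\sqrt2}{17}$ and set
\begin{equation*}
s := \beta d, \qquad l := \lfloor s\rfloor+1, \qquad k := \Big\lfloor\frac{2-\beta}{4}\,d\Big\rfloor, \qquad r := n-l-\Delta.
\end{equation*}
As $d \to \infty$, one has $r/d \to 1-\beta$ and $s_1/d \to 1-\frac34\beta > \beta$. The last condition in \eqref{numerology} holds for large $d$ provided that
\begin{equation*}
8(1-\beta)\big(\beta-\tfrac12\big) < (2-3\beta)^2, \qquad \text{that is,} \qquad 17\beta^2-24\beta+8 > 0.
\end{equation*}
This is true in the stated range. As $\beta$ increases to the right endpoint, $2/\beta$ decreases to $3+\frac1{\sqrt2}$. Thus Theorem~\ref{general thm} gives Theorem~\ref{generic thm}.

\section{Transverse equidistribution estimates}\label{eq sec}

\subsection{Overview}
The aim of this section is to estimate the broad function when the wave packets are tangential. The function is restricted to slices in the directions in which it is equidistributed. The frequency supports of the slices lie near graphs whose second derivatives may be as large as $\rho^{-1}$. To avoid a loss, a multilinear restriction estimate is needed which depends only on Lipschitz constants.

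\subsection{Multilinear restriction for Lipschitz graphs}
The next lemma is a variant of the theorem of Bennett--Carbery--Tao \cite{BCT}. The proof follows the method of Guth \cite{Guth15} and Bejenaru \cite{Bejenaru}.

\begin{lemma}\label{Lip lem}
Given $2 \leq k \leq n'$ and $\nu,\delta > 0$, there is $\eta > 0$ with the following property. Let $e_j = (-v_j,1) \in \R^{n'}$, for $1 \leq j \leq k$, be $\nu$-transverse, and suppose that $g_j(u)-\inn{v_j}{u}$ is $\eta$-Lipschitz on $\R^{n'-1}$. If $0 < \alpha \leq 1$ and
\begin{equation*}
\supp\hat F_j \subseteq \{(u,\zeta) : |u| \leq 4,\ |\zeta-g_j(u)| \leq \alpha\},
\end{equation*}
then
\begin{equation*}
\int_{\R^{n'}}\prod_{j=1}^k|F_j|^{\frac2{k-1}} \lesssim_{\nu,\delta} \alpha^{-\delta}\prod_{j=1}^k\big(\alpha\|F_j\|_2^2\big)^{\frac1{k-1}}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto the span $V$ of the $e_j$. For $y \in V$ put $W_L(y) := L^{-k}(1+|y|/L)^{-2k}$ and
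\begin{equation*}
E_{j,L}(y) := \int|F_j(x)|^2\,W_L(y-\pi x)\,\ud x, \qquad \Lambda(L) := \int_V\prod_{j=1}^kE_{j,L}^{\frac1{k-1}}.
\end{equation*}
The Fourier supports have bounded diameter. By the H\"older and Bernstein inequalities on the fibres of $\pi$, the integral to be estimated is $O(\Lambda(1))$. On the other hand, $\|E_{j,L}\|_{k/(k-1)} \lesssim L^{-1}\|F_j\|_2^2$, and so
\begin{equation*}
\Lambda(L) \lesssim \prod_j\big(L^{-1}\|F_j\|_2^2\big)^{\frac1{k-1}}.
\end{equation*}
It therefore suffices to show that
\begin{equation}\label{Lip step}
\Lambda(\eta L) \leq C_\nu\Lambda(L) \qquad \text{for $\eta^{-1} \leq L \leq \alpha^{-1}$,}
\end{equation}
with $C_\nu$ independent of $\eta$. One then chooses $\eta$ so that $C_\nu \leq \eta^{-\delta}$ and iterates.

Let $\tilde g$ be a mollification of $g_j-\inn{v_j}{\cdot\,}$ at scale $(\eta L)^{-1}$. It differs from this function by $O(L^{-1})$, and $|\nabla^i\tilde g| \lesssim_i L^{-1}(\eta L)^i$ for $i \geq 1$. For a fixed bump function $\psi$, the multiplier $\psi(L(\zeta-\inn{v_j}{u}-\tilde g(u)))$ equals $1$ on $\supp\hat F_j$. Hence
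\begin{equation}\label{reproduce}
F_j(x) = \int_\R L^{-1}\check\psi(t/L)\,\big[e(t\tilde g(D'))F_j\big](x-te_j)\,\ud t,
\end{equation}
where $e(t\tilde g(D'))$ is the Fourier multiplier with symbol $e(t\tilde g)$, acting in the first $n'-1$ variables.

The derivatives of order $i$ of this symbol are $O((\eta L)^i(1+|t|/L)^i)$. By Plancherel's theorem and the Leibniz rule, the $L^2$ operator norm between two $\eta L$-cubes at distance $M\eta L$ is $O_i((1+|t|/L)^i(1+M)^{-i})$ for every $i$. The multiplier is therefore bounded on $L^2(W_{\eta L}(y-\pi x)\,\ud x)$, uniformly in $y$, with norm $O((1+|t|/L)^{O(1)})$. Applying Cauchy--Schwarz to \eqref{reproduce},
\begin{equation*}
E_{j,\eta L}(y) \lesssim H_j(y) := \int_\R E_{j,\eta L}(y-te_j)\,L^{-1}(1+|t|/L)^{-10k}\,\ud t.
\end{equation*}

Tile $V$ by parallelepipeds $P$ with edges $Le_1,\dots,Le_k$. On $P$, the function $H_j$ is constant in the direction $e_j$ up to a bounded factor. Its average over $P$ is $O(\inf_PE_{j,L})$. The Loomis--Whitney inequality now gives
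\begin{equation*}
\int_P\prod_jH_j^{\frac1{k-1}} \lesssim \int_P\prod_jE_{j,L}^{\frac1{k-1}},
\end{equation*}
and \eqref{Lip step} follows on summing over $P$.
\end{proof}

\subsection{Wave packets tangential to linear subspaces}
Multilinear restriction estimates are known to improve when the frequency supports are thin \cite{Bejenaru}. The next lemma gives an improvement of this kind with explicit dependence on the degeneracy of the Hessian.

\begin{lemma}\label{eq lem}
Given $\nu,\delta > 0$, there is $\eta > 0$ with the following property. Let $h$ satisfy $|\nabla h|,|\nabla^2h| \leq \nu^{-1}$ on $B(0,4) \subset \R^d$, let $U \subseteq \R^d$ be a subspace and let $|v_0| \leq \nu^{-1}$. Let $0 < \alpha \leq \varrho \leq \eta$ and $\mu > 0$, and put
\begin{equation*}
\Xi := \{u : |\mathrm{proj}_U(\nabla h(u)-v_0)| \leq \alpha\}.
\end{equation*}
Suppose that $u_1,\dots,u_k \in \Xi\cap B(0,3)$ satisfy:
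\begin{enumerate}[i)]
\item the vectors $(-\nabla h(u_j),1)$ are $\nu$-transverse;
\item each $\nabla^2h(u_j)|_U$ has at least $r$ eigenvalues of modulus at least $\mu$;
\item $\|\nabla^2h(u)-\nabla^2h(u_j)\| \leq \eta\mu$ whenever $|u-u_j| \leq 2\varrho$.
\end{enumerate}
If $\hat F_j$ is supported in $\{(u,\zeta) : u \in \Xi,\ |u-u_j| \leq \varrho,\ |\zeta-h(u)| \leq \alpha\}$, then
\begin{equation}\label{eq est}
\int_{\R^n}\prod_{j=1}^k|F_j|^{\frac2{k-1}} \lesssim_{\nu,\delta} \alpha^{-\delta}(\alpha/\mu)^{\frac r{k-1}}\prod_{j=1}^k\big(\alpha\|F_j\|_2^2\big)^{\frac1{k-1}}.
\end{equation}
\end{lemma}

\begin{proof}
After a shear, $v_0 = 0$.

\medskip\noindent\textit{Choosing the slices.} There is an $r$-dimensional subspace $U' \subseteq U$ on which each of the forms $M_j := \nabla^2h(u_j)|_U$ has all its eigenvalues $\gtrsim\mu$ in modulus. To see this, let $\mu_{j,1} \geq \mu_{j,2} \geq \cdots$ be the singular values of $M_j$. The function
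\begin{equation*}
U' \mapsto \frac{\det(M_j|_{U'})}{\mu_{j,1}\cdots\mu_{j,r}}
\end{equation*}
has supremum norm $1$. It belongs to a fixed finite dimensional space of real analytic functions on the Grassmannian, which is connected. By compactness, a product of $k$ such functions has supremum norm $\gtrsim 1$, so all $k$ are $\gtrsim 1$ in modulus at some $U'$. The $i$th singular value of $M_j|_{U'}$ is at most $\mu_{j,i}$. The smallest is therefore $\gtrsim\mu_{j,r} \geq \mu$, as required.

\medskip\noindent\textit{Equidistribution among the slices.} Fix $j$ and split $U'$ into the positive and negative spectral subspaces of $M_j|_{U'}$. Write $u = (\xi,z_+,z_-)$ accordingly, where $\xi \perp U'$. Let $D\times D_+\times D_-$ be the product of the closed balls of radius $\varrho$ about the components of $u_j$. By iii), on this set
\begin{equation}\label{saddle}
\nabla^2_{z_+}h \gtrsim \mu, \qquad -\nabla^2_{z_-}h \gtrsim \mu
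\end{equation}
as quadratic forms. Thus, for fixed $\xi$, the derivative of $z \mapsto (\nabla_{z_+}h,-\nabla_{z_-}h)$ has symmetric part $\gtrsim\mu$. It follows that the set of $z \in D_+\times D_-$ with $(\xi,z) \in \Xi$ has diameter $O(\alpha/\mu)$.

For $y \in U'$ let $F_j^y$ be the restriction of $F_j$ to the slice $\{\mathrm{proj}_{U'}x' = y\} \cong \R^{n-r}$. By Plancherel's theorem and Cauchy--Schwarz in $z$,
\begin{equation}\label{slice bound}
\sup_y\|F_j^y\|_2^2 \lesssim (\alpha/\mu)^r\|F_j\|_2^2, \qquad \int_{U'}\|F_j^y\|_2^2\,\ud y = \|F_j\|_2^2.
\end{equation}

\medskip\noindent\textit{The frequency support of a slice.} For $\xi \in D$ define
\begin{equation*}
g_j(\xi) := \min_{z_+ \in D_+}\max_{z_- \in D_-}h(\xi,z_+,z_-).
\end{equation*}
Suppose that $u^* = (\xi,z_+^*,z_-^*) \in \Xi$ lies in $D\times D_+\times D_-$. By \eqref{saddle}, $h$ is convex in $z_+$ and concave in $z_-$, and $|\nabla_zh(u^*)| \leq \alpha$. Hence
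\begin{equation*}
h(u^*)-\alpha \leq \min_{z_+}h(\xi,z_+,z_-^*) \leq g_j(\xi) \leq \max_{z_-}h(\xi,z_+^*,z_-) \leq h(u^*)+\alpha.
\end{equation*}
So $F_j^y$ has Fourier support in $\{|\zeta-g_j(\xi)| \leq 2\alpha\}$.

Let $v_j := \nabla_\xi h(u_j)$. Taking maxima and minima preserves Lipschitz bounds. Therefore $g_j-\inn{v_j}{\cdot\,}$ is $O_\nu(\eta)$-Lipschitz on $D$, \emph{independently of $\mu$}, and it extends to the whole space with the same constant. Since $\nabla h(u_j) = v_j+O(\alpha)$, the vectors $(-v_j,1)$ are transverse with a constant depending only on $\nu$.

For small $\eta$, Lemma~\ref{Lip lem} now applies on each slice. It remains to integrate in $y$. By H\"older's inequality and \eqref{slice bound},
\begin{align*}
\int_{U'}\prod_j\|F_j^y\|_2^{\frac2{k-1}}\,\ud y &\leq \prod_j\Big(\sup_y\|F_j^y\|_2^2\Big)^{\frac1{k(k-1)}}\Big(\int_{U'}\|F_j^y\|_2^2\,\ud y\Big)^{\frac1k}\\
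&\lesssim (\alpha/\mu)^{\frac r{k-1}}\prod_j\|F_j\|_2^{\frac2{k-1}}.\qedhere
\end{align*}
\end{proof}

\subsection{The tangential estimate}
Assume the hypotheses of Theorem~\ref{general thm} and define
\begin{equation}\label{p and b}
p := 2+\frac2s, \qquad b := \frac rs\cdot\frac{2s-d}{2s_1-d}, \qquad N_0 := C_0K^{k-2}.
\end{equation}
Here $K$ and $C_0$ are integers, and $C_0$ is large but independent of $K$. The letter $I$ runs over the subsets of $\{1,\dots,n\}$ with $l+1$ elements, and $\R^I$ is the corresponding coordinate subspace. The notation of \S\ref{wp sec} is in force.

\begin{proposition}\label{tang prop}
Suppose that $\rho$ is sufficiently small and $R$ is sufficiently large, depending on $K$ and $\delta$. Let $g = \sum_{T \in \T'}f_T$ for some $\T' \subseteq \T$, and let $Y$ be a union of lattice $w$-cubes $q$ meeting $B_R$, with centres $x_q$. Suppose that for every $q$ and $I$ there is a unit vector $\mathbf{n}_{q,I} \in \R^I$ such that
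\begin{equation}\label{tangency}
|\inn{G(x_q/\lambda;\omega_T)}{\mathbf{n}_{q,I}}| \lesssim \alpha \qquad \text{for all $T \in \T'$ meeting $2q$.}
\end{equation}
Then
\begin{equation*}
\int_Y(\Br_{N_0}g)^p \lesssim_{K,\delta} R^{O(\delta)}\rho^{-b}\|f\|_2^p,
\end{equation*}
where the constant in $O(\delta)$ depends only on $n$.
\end{proposition}

\begin{proof}
Normalise $\|f\|_2 = 1$. Fix $q$ and let $g_q$ be the sum of those $f_T$, $T \in \T'$, for which $T$ meets $2q$. On $q$ one may replace $g$ by $g_q$, with an error $\RD(R)$. Let $h$ be the graphing function at $x_q/\lambda$. Let $\Omega_q$ be the image of $\supp g_q\cap B(0,2)$ under the map $\omega \mapsto u = \partial_{x'}\tilde\phi(x_q/\lambda;\omega)$. This set may be assumed to be non-empty; fix $u_0 \in \Omega_q$.

\medskip\noindent\textit{The normal space.} Any family of unit vectors $\mathbf{n}_I \in \R^I$ spans a space of dimension at least $n-l$. Otherwise its orthogonal complement would have dimension at least $l+1$, and so would project onto some $\R^I$, forcing $\mathbf{n}_I = 0$. By compactness, some $n-l$ of the $\mathbf{n}_{q,I}$ have wedge product $\gtrsim 1$.

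By \eqref{tangency}, every unit vector $\mathbf{n} = (\mathbf{n}',\mathbf{n}_n)$ in their span satisfies $\inn{\nabla h(u)}{\mathbf{n}'} = \mathbf{n}_n+O(\alpha)$ on $\Omega_q$. In particular $|\mathbf{n}'| \gtrsim 1$. Projecting the span to $\R^d$ gives a subspace $U$ of dimension $n-l$ with
\begin{equation}\label{silhouette}
|\mathrm{proj}_U(\nabla h(u)-\nabla h(u_0))| \lesssim \alpha \qquad \text{for $u \in \Omega_q$.}
\end{equation}

Let $\gamma$ be given by Definition~\ref{adm def} and put $\mu := \gamma\rho/2$. Call $u \in \Omega_q$ \emph{good} if $\nabla^2h(u)|_U$ has at least $r$ eigenvalues of modulus at least $\mu$. By \eqref{h expansion} and \eqref{silhouette}, the set $\Omega_q$ lies within $O(\alpha+\rho) \leq \gamma$ of $u_0+U^Q$. By \eqref{h expansion} again, any point which is not good is exceptional. Admissibility therefore gives:
\begin{equation}\label{few bad}
\text{the points which are not good lie in $O(K^{k-2})$ balls of radius $K^{-1}$.}
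\end{equation}

\medskip\noindent\textit{Selecting transverse caps.} Let $K_1$ be large, depending on $K$ and $\delta$. Write each $\chi_\tau$ as a sum of $O(K_1^d)$ functions $\chi_\theta \geq 0$, supported in balls $\theta$ of radius $K_1^{-1}$. Whenever $\chi_\theta g_q \neq 0$, fix $u_\theta \in \Omega_q$ corresponding to a point of its support.

Let $B$ be a $K$-cube meeting $q$ on which $\Br_{N_0}g_q > 0$. There are more than $N_0$ caps $\tau$ which have a piece $\theta$ with
\begin{equation*}
\|T^\lambda(\chi_\theta g_q)\|_{L^\infty(B)} \gtrsim K_1^{-d}\,\Br_{N_0}g_q|_B.
\end{equation*}
The $K^{-1}$-neighbourhood of an affine subspace of dimension at most $k-2$ accounts for $O(K^{k-2})$ caps $\tau$. By this and \eqref{few bad}, if $C_0$ is large, one can choose $\theta_1,\dots,\theta_k$ among these pieces so that each $u_{\theta_j}$ is good and lies at distance at least $K^{-1}$ from the affine span of its predecessors. By \eqref{h expansion}, the vectors $(-\nabla h(u_{\theta_j}),1)$ are $\nu$-transverse for some $\nu = \nu(K)$.

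\medskip\noindent\textit{The estimate on one cube.} Multiply $T^\lambda(\chi_\theta g_q)$ by a smooth cutoff which equals $1$ on $2q$ and is supported in $4q$. On $4q$ the $x$-gradient of the phase varies by $O(w/\lambda) = O(R^{-\delta}\alpha)$, and $\alpha w = R^{3\delta}$. By non-stationary phase, the product agrees up to $\RD(R)$ with a function $F_\theta$ whose Fourier transform is supported within $\alpha$ of
\begin{equation*}
\{(u,h(u)) : u \in \Omega_q,\ |u-u_\theta| \lesssim K_1^{-1}\}.
\end{equation*}
H\"ormander's estimate gives $\|F_\theta\|_2^2 \lesssim w\|\chi_\theta g_q\|_2^2$.

Since $\nabla^3h = O(\rho)$, the Hessian varies by $O(\rho/K_1)$ on the relevant ball about $u_\theta$. This is at most $\eta\mu$ if $K_1$ is large, \emph{uniformly in $\rho$}. Thus Lemma~\ref{eq lem} applies to $F_{\theta_1},\dots,F_{\theta_k}$, with $\varrho \sim K_1^{-1}$ and with $\alpha$ replaced by a constant multiple of itself. It also applies to arbitrary translates of these functions. Their Fourier supports are bounded, so the locally constant property gives
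\begin{equation*}
\|F_\theta\|_{L^\infty(B)}^{\frac2{k-1}} \lesssim_K \int|F_\theta(x+y)|^{\frac2{k-1}}(1+|y|)^{-2n}\,\ud y \qquad \text{for $x \in B$.}
\end{equation*}
Consequently, up to a $\RD(R)$ term,
\begin{equation*}
\int_q(\Br_{N_0}g)^{\frac{2k}{k-1}} \lesssim R^{O(\delta)}(R^{1/2}\rho)^{-\frac r{k-1}}\sum_{\theta_1,\dots,\theta_k}\prod_{j=1}^k\|\chi_{\theta_j}g_q\|_2^{\frac2{k-1}},
\end{equation*}
where the sum is over the tuples selected for some $B$ meeting $q$.

\medskip\noindent\textit{Summing over the cubes.} There are $O_{K,\delta}(1)$ tuples in all. Fix one which is selected for some $q$, and let $\T_j$ consist of the $T$ for which $\supp f_T$ meets $\theta_j$. Throughout $2B_R$, the tubes of $\T_j$ have directions within $O(K_1^{-1}+\alpha+\lambda^{-\delta})$ of a fixed vector, and these $k$ vectors are $\nu$-transverse. Moreover,
\begin{equation*}
\|\chi_{\theta_j}g_q\|_2^2 \lesssim \sum_{T \in \T_j:\,T\cap2q \neq \emptyset}\|f_T\|_2^2.
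\end{equation*}
For $t > 0$ write $\mathcal{I}(t) := \big(\int_Y(\Br_{N_0}g)^{2+2/t}\big)^t$. Lemma~\ref{Kakeya lem} gives
\begin{equation}\label{k-linear end}
\mathcal{I}(k-1) \lesssim R^{O(\delta)}(R^{1/2}\rho)^{-r}.
\end{equation}

\medskip\noindent\textit{Interpolation.} By H\"older's inequality and the first bound in \eqref{classical},
\begin{equation}\label{s1 bound}
\mathcal{I}(s_1) \leq \mathcal{I}(k-1)\Big(\int_Y(\Br_{N_0}g)^2\Big)^{r/2} \lesssim R^{O(\delta)}\rho^{-r}.
\end{equation}
The second bound in \eqref{classical} gives $\mathcal{I}(d/2) \lesssim 1$. H\"older's inequality also shows that $\log\mathcal{I}$ is convex. Hence $\mathcal{I}(s) \lesssim R^{O(\delta)}\rho^{-bs}$, which is the desired estimate.
\end{proof}

\section{Proof of the broad estimate}\label{broad sec}

\begin{proposition}\label{broad prop}
Let $p$ and $b$ be as in \eqref{p and b}. For each $\varepsilon > 0$ there is an integer $A$, independent of $K$, with the following property. If $\rho$ is sufficiently small, depending on $K$ and $\varepsilon$, then every $\rho$-phase satisfies
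\begin{equation*}
\int_{X_\lambda}(\Br_{AK^{k-2}}f)^p \lesssim_{K,\varepsilon} \lambda^\varepsilon\rho^{-b}\|f\|_2^p.
\end{equation*}
\end{proposition}

\begin{proof}
Fix $\delta > 0$, small in terms of $\varepsilon$. For $i \geq 0$ let $M_i(R)$ be the least constant such that
\begin{equation*}
\int_{B_R\cap X_\lambda}(\Br_{iN_0}f)^p \leq M_i(R)\,\rho^{-b}\|f\|_2^p.
\end{equation*}
This is required for all sufficiently small $\rho$, all $\rho$-phases, all $\lambda$ with $R \leq \lambda^{1-\delta}$ and all balls $B_R$ centred in $X_\lambda$. Trivially, $M_i(R) \lesssim R^n$. It will be shown that, for large $R$,
\begin{equation}\label{recursion}
M_{i+1}(R) \leq \tfrac12M_{i+1}(R/2)+C_{K,\delta}\big(M_i(R^{1-\delta})+R^{O(\delta)}\big).
\end{equation}
Induction on $i$ and $R$ then gives $M_i(R) \lesssim_{i,K,\delta} R^{n(1-\delta)^i}+R^{O(\delta)}$. Choose $i$ with $(1-\delta)^i \leq \delta$, and cover $X_\lambda$ by $O(\lambda^{n\delta})$ balls of radius $\lambda^{1-\delta}$. The proposition follows with $A = iC_0$.

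To prove \eqref{recursion}, normalise $\|f\|_2 = 1$ and let $\mathfrak{m}$ be the measure with density $(\Br_{(i+1)N_0}f)^p$ on $B_R\cap X_\lambda$. Denote its total mass by $|\mathfrak{m}|$. Let $D$ be a large constant. For each $I$, apply Lemma~\ref{partition lem} to the projection of $\mathfrak{m}$ to $\R^I$, and regard the resulting polynomial $P_I$ as a function on $\R^n$. Let $\mathcal{W}_I$ be the $10w$-neighbourhood of its zero set.

\medskip\noindent\textbf{Cellular case.} Suppose that $\mathfrak{m}(\bigcap_I\mathcal{W}_I) \leq |\mathfrak{m}|/2$. Then $\mathfrak{m}(\R^n\setminus\mathcal{W}_I) \gtrsim |\mathfrak{m}|$ for some $I$. The $O(D^{l+1})$ cylindrical cells $O$ of $P_I$ each have mass $O(D^{-l-1}|\mathfrak{m}|)$. Hence $\gtrsim D^{l+1}$ of them satisfy
\begin{equation*}
\mathfrak{m}(O\setminus\mathcal{W}_I) \gtrsim D^{-l-1}|\mathfrak{m}|.
\end{equation*}
Let $f_O$ be the sum of the $f_T$ for which $\Gamma_T$ enters $O$. The restriction of $P_I$ to $\Gamma_T$ is a polynomial of degree $O_\delta(D)$, so each curve enters $O_\delta(D)$ cells. Thus one of the above cells has $\|f_O\|_2^2 \lesssim_\delta D^{-l}$.

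If a tube $T$ meets a $K$-cube which meets $O\setminus\mathcal{W}_I$, then $\Gamma_T$ enters $O$. On $O\setminus\mathcal{W}_I$ one may therefore replace $f$ by $f_O$. Covering $B_R\cap X_\lambda$ by $O(1)$ balls of radius $R/2$,
\begin{equation*}
|\mathfrak{m}| \leq C_\delta D^{l+1-lp/2}M_{i+1}(R/2)\rho^{-b}+\RD(R).
\end{equation*}
The exponent of $D$ is $1-l/s < 0$. Fix $D$ so large that $C_\delta D^{1-l/s} \leq \frac12$.

\medskip\noindent\textbf{Algebraic case.} Now suppose that $\mathfrak{m}(\bigcap_I\mathcal{W}_I) > |\mathfrak{m}|/2$. By pigeonholing, one may choose a non-singular factor of each $P_I$, with zero set $Z_I$, so that
\begin{equation*}
\mathfrak{m}(\mathcal{W}) \gtrsim_D |\mathfrak{m}|, \qquad \text{where} \quad \mathcal{W} := \bigcap_IN_{10w}(Z_I).
\end{equation*}
Cover $B_R\cap X_\lambda$ by boundedly overlapping balls $B'$ of radius $R^{1-\delta}$, centred in this set. Let $C_1$ be a large dimensional constant. Call $T$ \emph{transverse} in $B'$ if, for some $I$, there are $z \in Z_I\cap2B'$ and $y \in \Gamma_T$ with $|y-z| \leq C_1w$ and $\angle(T_y\Gamma_T,T_zZ_I) > \alpha$. Let $f_{B'}$ be the sum of the transverse packets and $g_{B'}$ the sum of the others. By \eqref{triangle},
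\begin{equation*}
|\mathfrak{m}| \lesssim_D \sum_{B'}\int_{B'\cap X_\lambda}(\Br_{iN_0}f_{B'})^p+\sum_{B'}\int_{B'\cap B_R\cap\mathcal{W}}(\Br_{N_0}g_{B'})^p+\RD(R).
\end{equation*}

By Lemma~\ref{crossing lem}, each tube is transverse in $O_{D,\delta}(1)$ of the balls. Hence $\sum_{B'}\|f_{B'}\|_2^p \lesssim 1$, and the first sum is $O(M_i(R^{1-\delta})\rho^{-b})$.

For the second sum, let $q$ be a lattice $w$-cube meeting $B'\cap B_R\cap\mathcal{W}$. For each $I$ choose a point of $Z_I$ within $O(w)$ of $q$, and let $\mathbf{n}_{q,I}$ be the unit normal there. It lies in $\R^I$, because $Z_I$ is a cylinder. Every non-transverse tube meeting $2q$ then satisfies \eqref{tangency}. There are $O(R^{n\delta})$ balls $B'$, so Proposition~\ref{tang prop} bounds the second sum by $O(R^{O(\delta)}\rho^{-b})$. This proves \eqref{recursion}.
\end{proof}

\section{From broad to linear estimates}\label{linear sec}

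\subsection{Proof of Theorem~\ref{general thm}}
By interpolation with the trivial $L^\infty$ bound, it suffices to take $p = 2+\frac2s$. Fix $\varepsilon > 0$, let $A$ be given by Proposition~\ref{broad prop} and put $N := AK^{k-2}$. The constant $K$ is chosen below. Let $\rho_0$ be sufficiently small, and $\lambda$ sufficiently large, in terms of $K$ and $\varepsilon$. Here $T^\lambda$ again denotes the operator of \S\ref{red sec}, and a tilde marks operators defined by $\rho$-phases.

\medskip\noindent\textit{Narrow decoupling.} Consider a $\rho$-phase with $\rho \leq \rho_0$, a large parameter $\lambda'$ and a function $g$ supported in the unit ball. For a $K$-cube $B$, let $\mathcal{N}(B)$ consist of the $N$ caps for which $\|\tilde T_\tau g\|_{L^\infty(B)}$ is largest. On $B$,
\begin{equation*}
|\tilde T^{\lambda'}g| \leq \Big|\sum_{\tau \in \mathcal{N}(B)}\tilde T_\tau g\Big|+O(K^d)\,\Br_Ng.
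\end{equation*}
Fix $x_n$, and multiply $\tilde T_\tau g$ by a smooth cutoff in $x'$ which equals $1$ on $[-\lambda',\lambda']^d$ and is supported in the double of this cube. Since $\partial_{x'}\tilde\phi = \omega+O(\rho)$, the product has Fourier support in $2\tau$, up to a rapidly decaying error. Multiplication by a Schwartz function adapted to $B$, with Fourier support in $B(0,K^{-1})$, enlarges this to $3\tau$.

Any $N$ functions $F_\tau$ with such Fourier supports satisfy
\begin{equation*}
\Big\|\sum_\tau F_\tau\Big\|_p^p \lesssim N^{p-2}\sum_\tau\|F_\tau\|_p^p,
\end{equation*}
by interpolation between $p = 2$ and $p = \infty$. Sum over $B$ and integrate in $x_n$. With $X^* := [-2\lambda',2\lambda']^d\times[-\lambda',\lambda']$, this gives
\begin{equation}\label{narrow}
\int_{X_{\lambda'}}|\tilde T^{\lambda'}g|^p \leq CN^{p-2}\sum_\tau\int_{X^*}|\tilde T_\tau g|^p+C_K\int_{X_{\lambda'}}(\Br_Ng)^p+\RD(\lambda')\|g\|_2^p,
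\end{equation}
where $C$ is independent of $K$.

\medskip\noindent\textit{Rescaling.} Let $f$ be supported in $B(\omega_0,\rho)$, where $\rho \leq \rho_0$ and $\lambda' := \lambda\rho^2 \geq \lambda^\varepsilon$. For a large constant $C_2$, put
\begin{equation*}
X(\rho) := \{x : |x'|_\infty \leq (2-C_2\rho)\lambda,\ |x_n| \leq \lambda\}.
\end{equation*}
Cover $X(\rho)$ by the regions
\begin{equation*}
\{x : |\partial_\omega\phi(x/\lambda;\omega_0)-v|_\infty \leq \rho,\ |x_n| \leq \lambda\}, \qquad v \in \rho\Z^d,
\end{equation*}
which meet it. The regions of twice the width have bounded overlap and lie in $X(\rho/K)$.

The change of variables of \S\ref{rescale sec}, followed by a dilation, maps each region to $X_{\lambda'}$ and its double to $X^*$. The original volume element is $\sim\rho^{d-2n}$ times the new one. The function $|T^\lambda f|$ becomes $\rho^d|\tilde T^{\lambda'}g_v|$, where
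\begin{equation*}
g_v(\omega) := e(\lambda\rho\inn{v}{\omega})f(\omega_0+\rho\omega).
\end{equation*}
By non-stationary phase in $\omega$, each $\tilde T_\tau g_v$ changes by only $\RD(\lambda)\|g_v\|_2$ if $\hat g_v$ is restricted to a ball of radius $O(\lambda')$ about the origin. Call the resulting function $g_v'$. The modulations $\lambda\rho v$ lie in $\lambda'\Z^d$, so by Plancherel's theorem and H\"older's inequality,
\begin{equation*}
\sum_v\|g_v'\|_2^p \lesssim \|f(\omega_0+\rho\,\cdot\,)\|_2^p \lesssim \rho^{-d}\|f\|_p^p.
\end{equation*}
Apply \eqref{narrow} to $g_v$ and Proposition~\ref{broad prop} to $g_v'$, and sum over $v$. The result is
\begin{equation}\label{one step}
\int_{X(\rho)}|T^\lambda f|^p \leq CN^{p-2}\sum_\tau\int_{X(\rho/K)}|T^\lambda f_\tau|^p+C_{K,\varepsilon}\lambda^\varepsilon\rho^{dp-2n-b}\|f\|_p^p.
\end{equation}
Here $f_\tau(\omega) := \chi_\tau(\rho^{-1}(\omega-\omega_0))f(\omega)$ is supported in a ball of radius $\rho/K$, and $\sum_\tau\|f_\tau\|_p^p \leq \|f\|_p^p$.

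If instead $\lambda\rho^2 < \lambda^\varepsilon$, interpolate $\|T^\lambda f\|_2^2 \lesssim \lambda\|f\|_2^2$ with $\|T^\lambda f\|_\infty \lesssim \rho^d\|f\|_\infty$ to obtain
\begin{equation}\label{last step}
\int_{X(\rho)}|T^\lambda f|^p \lesssim \lambda\rho^{d(p-2)}\|f\|_p^p \leq \lambda^\varepsilon\rho^{dp-2n}\|f\|_p^p.
\end{equation}

\medskip\noindent\textit{Iteration.} Split a general $f$ into $O_{K,\varepsilon}(1)$ pieces supported in balls of radius $\rho_0$. Apply \eqref{one step} with $\rho = \rho_0K^{-i}$ for $i = 0,1,\dots$, until \eqref{last step} becomes available. This gives
\begin{equation*}
\int_{X_\lambda}|T^\lambda f|^p \lesssim_{K,\varepsilon} \lambda^\varepsilon\sum_{0 \leq i \leq \log_K\lambda}\big(CA^{p-2}K^{-\vartheta}\big)^i\|f\|_p^p,
\end{equation*}
where
\begin{equation*}
\vartheta := dp-2n-b-(k-2)(p-2) = \frac{2(d+2-k-s)}{s}-b.
\end{equation*}
The last condition in \eqref{numerology} says precisely that $\vartheta \geq 0$. Since $C$ and $A$ do not depend on $K$, one may choose $K$ so that $CA^{p-2} \leq K^\varepsilon$. The right-hand side is then $O_\varepsilon(\lambda^{2\varepsilon}\|f\|_p^p)$. This proves Theorem~\ref{general thm}, and with it Theorems~\ref{main thm} and~\ref{generic thm}. \qed

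\subsection{Proof of Theorem~\ref{analytic thm}}
Let $d = 2m$, $k = l = m+1$ and $r = 1$. Admissibility was used above only to obtain \eqref{few bad}. Here \eqref{few bad} is established with $\mu$ equal to a higher power of $\rho$.

Let $h_*$ be a graphing function of the original phase, let $\dim U = m$ and fix a point $\bar u$. By H2), the set
\begin{equation*}
\Xi_* := \{u : \mathrm{proj}_U(\nabla h_*(u)-\nabla h_*(\bar u)) = 0\}
\end{equation*}
is an analytic $m$-dimensional manifold. Its tangent space at $u$ is the orthogonal complement of $U$ with respect to $\nabla^2h_*(u)$. Suppose that $\nabla^2h_*|_U$ vanished on $\Xi_*$ near $\bar u$. The tangent spaces would then all equal $U$, so $\Xi_*$ would agree locally with $\bar u+U$, and $h_*$ would be affine on it. This is excluded by hypothesis.

Thus $\nabla^2h_*|_U$ vanishes to finite order along $\Xi_*$ at $\bar u$. By compactness in $(x,U,\bar u)$, there is some $\kappa \geq 1$ such that one of its derivatives of order at most $\kappa$ along $\Xi_*$ always has size $\gtrsim 1$.

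Now return to the proof of Proposition~\ref{tang prop}, and suppose first that $\alpha \leq \rho^{\kappa+1}$. By \eqref{rescaled h} and \eqref{silhouette}, the set $\Omega_q$ lies within $O(\alpha)$ of a $\rho^{-1}$-dilate of some $\Xi_*$, up to a bounded linear change of variables. In a chart on this dilate, some entry of $\nabla^2h|_U$ has the form
\begin{equation*}
cP+O(\rho^{\kappa+1}), \qquad c \gtrsim \rho^\kappa,
\end{equation*}
where $P$ is a polynomial of degree at most $\kappa$ whose largest coefficient has modulus $1$.

Define good points using $\mu := \gamma\rho^\kappa$. The remaining points lie within $O(\alpha)$ of a sublevel set $\{|P| \lesssim \gamma+\rho\}$. If $\gamma$ and $\rho$ are small in terms of $K$, then by compactness the relevant bounded part of this set lies within $K^{-1}$ of the zero set of some non-zero polynomial of degree at most $\kappa$. By Wongkew's theorem \cite{Wongkew} it is covered by $O_\kappa(K^{m-1})$ balls of radius $K^{-1}$. This is \eqref{few bad}.

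To ensure hypothesis iii) of Lemma~\ref{eq lem}, take the balls $\theta$ to have radius $\rho^\kappa/K_1$, which exceeds $\alpha$ when $\rho$ is small. The number of these balls, and hence the cost of selecting the tuples, is $O_{K,\delta}(\rho^{-O_\kappa(1)})$. The rest of the argument is unchanged, and \eqref{s1 bound} becomes
\begin{equation*}
\mathcal{I}(s_1) \lesssim R^{O(\delta)}\rho^{-r'}
\end{equation*}
for some $r' = r'(n,\kappa)$. If instead $\alpha > \rho^{\kappa+1}$, then $R \leq \rho^{-4(\kappa+1)}$, and the same bound is trivial once $r'$ is large enough.

Propositions~\ref{tang prop} and~\ref{broad prop} therefore hold for $m < s \leq m+\frac12$, with $b = r'(2s-d)/s$. In the final iteration,
\begin{equation*}
s\vartheta = 2(m+1-s)-2r'(s-m),
\end{equation*}
which is positive when $s$ is sufficiently close to $m$. Hence \eqref{main est} holds for some $p = 2+\frac2s < 2\cdot\frac{n+1}{n-1}$. \qed

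\end{document}
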